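# Sedimentation of Particles with Order One Inertia in a Navier-Stokes Fluid: Global Derivation of the Vlasov-Navier-Stokes Equation for Independent Initial Data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ rigid spheres of radius $1/(6\pi N)$ that move by Newton's law in a three-dimensional incompressible Navier-Stokes fluid with no-slip conditions. Both phases have inertia of order one, the dynamics contains no noise, and the initial positions and velocities are independent samples of a bounded density with finite energy. We prove that, almost surely and on every finite time interval, all limit points of weak solutions are Leray solutions of the Vlasov-Navier-Stokes equation. No smallness or regularity is assumed. If the limit equation has a regular solution, the whole sequence converges to it.

Collisions are allowed. The only change to the classical dynamics is that a group of spheres is removed when close encounters have linked more than a fixed, arbitrarily large number of them. We show that only a vanishing fraction of the spheres has a close encounter at all. For the unmodified system the same conclusions hold unless linked groups of unbounded size form.

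The proof is a counting argument. The action of any weak solution on most particles is reproduced, with an error below the fluctuation scale $N^{-1/2}$, by one of $e^{o(N)}$ deterministic velocity fields. None of these fields can make a positive fraction of an independent sample collide.

## 1 Introduction

We consider $N$ homogeneous rigid spheres $B_i=\overline{B_R(X_i)}$ in a viscous fluid that fills the rest of the torus $\mathbb T^3$. In dimensionless form, the equations are

$$
\dot X_i=V_i,\qquad m\dot V_i=\frac gN+\int_{\partial B_i}\sigma[u_N]n\,d\mathcal H^2,\qquad J\dot\Omega_i=\int_{\partial B_i}(x-X_i)\times\sigma[u_N]n\,d\mathcal H^2, \tag{1.1}
$$

$$
\begin{cases}
\partial_tu_N+u_N\cdot\nabla u_N-\Delta u_N+\nabla p_N=0,\quad \operatorname{div}u_N=0&\text{in }\mathbb T^3\setminus\bigcup_iB_i,\\
u_N=V_i+\Omega_i\times(x-X_i)&\text{in }B_i.
\end{cases} \tag{1.2}
$$

Here $g\in\mathbb R^3$ is gravity, $\sigma[u]=2eu-p\,\mathrm{Id}$ is the stress, $eu$ is the symmetric gradient, and $J=\frac25mR^2$. We take

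$$R=\frac1{6\pi N},\qquad m=\frac1N+|B_R|.$$

Then the relaxation time of a sphere and the total drag of the cloud are of order one. The expected limit is the Vlasov-Navier-Stokes equation

$$
\begin{cases}
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((g+u-v)f\big)=0,\\
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=\int(v-u)f\,dv,\qquad\operatorname{div}u=0 .
\end{cases} \tag{1.3}
$$

Höfer and Schubert [HS23b] gave the first derivation of a Vlasov-fluid system from rigid particles. They name three restrictions of their result:

- the fluid has no inertia;
- the initial configuration obeys a minimal distance condition that random configurations violate;
- the particle inertia tends to zero.

We remove all three. We also dispense with any regularity of the limit, so that our result is global in time for large data.

One restriction of a different kind remains. Since $N^2R^2\sim1$, collisions occur with a probability that is not small. We allow them, with whatever outcome a weak solution produces. However, we do not prove that they cannot trigger an avalanche of further collisions. Instead we interrupt avalanches: when close encounters link too many spheres, these spheres are replaced by fluid. The threshold is arbitrary. If it is large, then for independent trajectories the probability that the rule is ever applied tends to zero (Remark 5.2).

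### 1.1 Previous results

**Derivations from rigid particles.** For prescribed particles, the drag term in (1.3) arises by homogenization [All91, DGR08, FNN16]. For moving spheres in a Stokes fluid with vanishing inertia, [HS23a] obtains the transport-Stokes equation and [HS23b] identifies the Vlasov-Stokes equation as a better approximation. Order one inertia is treated in [HMS25], for monokinetic data, short times and a Stokes fluid. In a Navier-Stokes fluid, [FRZ23] gives conditions under which a cloud of small bodies is negligible, and [BFRZ24] obtains a Brinkman term from very heavy bodies. We know of no earlier derivation of (1.3) from (1.1)–(1.2).

**Derivations from intermediate models.** In [FLR19, FLR21, GOPR26] the boundary condition is replaced by a postulated, smeared out drag force. In [BDGR17, LX26] the starting point is a system of Boltzmann equations.

**The Cauchy problems.** Weak solutions for rigid bodies in a Navier-Stokes fluid are constructed in [DE99] up to the first contact and in [Fei03] globally. Global weak solutions of (1.3) are constructed in [AB97, BDGM09]. In three dimensions, uniqueness is open in both cases.

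**Singular mean-field limits.** The results in [HJ15, LP17] on second-order systems compare the particles with the flow of a regular limit solution. No such flow is available here.

### 1.2 Key novelties and elements of the proof

**The scale $N^{-1/2}$.** In unit time a particle passes within distance $b$ of about $Nb^2$ others. To show that most particles do not collide, one must therefore locate them with an error $o(N^{-1/2})$. The mean-field flow cannot do this, because the fluctuations have size $N^{-1/2}$. Weak solutions also offer no Liouville theorem and no stability estimate.

**Counting velocity fields.** We do not try to determine the fluid velocity. We only show that its effect has a short description. By the energy inequality, $u_N$ solves the linear unsteady Stokes equation with a right-hand side that is, up to a small error, a measure of bounded mass. This measure contains the drag forces, the convective term and the initial datum. We replace it by $O(N^{0.98})$ point impulses and show that most trajectories change by less than $N^{-1/2}$. The possible choices of impulses form a deterministic family of $\exp(O(N^{0.98}\log N))$ fields.

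In each of these fields the particles move independently, so that many collisions are exponentially unlikely. A union bound then covers all weak solutions at once.

**The near field.** The forces of nearby spheres cannot be described in this way. We estimate them deterministically. The bound on the size of linked groups is used to construct test functions, and to prevent the few spheres that we lose track of from deflecting many others.

**Borrowed ideas.** The sampling of impulses is Maurey's empirical method [Pis81], with the refinement for convex hulls due to Dudley and to Ball and Pajor [Dud87, BP90]. The stability of most trajectories in a Sobolev field follows Crippa and De Lellis [CDL08]. The weighted average in our drag law goes back to [HS23a, Lemma 5.1], and the cutoffs at graded scales to [FRZ23]. Section 5 uses the disjointness argument of Erdős and Tetali [ET90].

### 1.3 Structure of the remainder of the paper

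Section 2 contains the definitions and results. Section 3 extracts two identities from the weak formulation. Section 4 constructs the family of velocity fields, and Section 5 uses it to count encounters. We pass to the limit in Section 6. Appendix A proves weak-strong uniqueness for (1.3).

## 2 Main results

### 2.1 Weak solutions and clusters

Fix $T>0$. The data are $z_i=(X_i^0,V_i^0)$, $1\le i\le N$, and a divergence free $u_N^0\in L^2(\mathbb T^3)$. We write $\delta_B=\mathbf 1_B/|B|$.

**Definition 2.1.** A *weak solution* consists of

- times $T_i\in[0,T]$;
- Lipschitz curves $X_i:[0,T_i]\to\mathbb T^3$ with $X_i(0)=X_i^0$;
- a divergence free field $u_N\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$.

Sphere $i$ is *present* for $t<T_i$, and it is *removed* if $T_i<T$. Present spheres have disjoint interiors. On each of them $u_N$ is a rigid velocity with mean $V_i=\dot X_i$, and $u_N^0=V_i^0$ on $B_i(0)$ if $T_i>0$. With $\rho_N=1+\frac1N\sum_{T_i>t}\delta_{B_i(t)}$ we require

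$$
\int_0^T\!\!\int\Big(\rho_Nu_N\cdot(\partial_t\phi+u_N\cdot\nabla\phi)-2eu_N:e\phi+(\rho_N-1)g\cdot\phi\Big)+\int\rho_N(0)u_N^0\cdot\phi(0)=0 . \tag{2.1}
$$

Here $\phi$ is any divergence free Lipschitz field with $\phi(T)=0$ such that, for each $i$ with $T_i>0$, $e\phi=0$ near $\{(t,x):t\le T_i,\ x\in B_i(t)\}$ and $\phi(T_i)=0$ near $B_i(T_i)$. We also require, for almost every $t$,

$$
\frac12\int\rho_N|u_N|^2(t)+\int_0^t\|\nabla u_N\|_2^2\le\frac12\int\rho_N(0)|u_N^0|^2+\int_0^t\!\!\int(\rho_N-1)g\cdot u_N . \tag{2.2}
$$

If no sphere is removed, this is the usual notion of weak solution to (1.1)–(1.2). A removed sphere is replaced by fluid. The empirical density is

$$f_N(t)=\frac1N\sum_{T_i>t}\delta_{X_i(t)}\otimes\delta_{V_i(t)} .$$

For $i\neq j$ and $t\le T_i\wedge T_j$ we measure the closeness of two spheres by

$$
\mathcal I_{ij}(t)=\sup_{s\le t}\frac1{|X_i(s)-X_j(s)|}+\int_0^t\frac{ds}{|X_i(s)-X_j(s)|^2}.
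$$

A passage at distance $b$ with relative speed of order one gives $\mathcal I_{ij}\sim1/b$. We set $r=N^{-0.65}$ and call $i$ and $j$ *linked* once $\mathcal I_{ij}\ge1/r$.

**Definition 2.2.** A weak solution is *$M$-admissible* if $\{1,\dots,N\}$ can be partitioned into *clusters* of at most $M$ elements such that:

1. $\mathcal I_{ij}(T_i\wedge T_j)\le1/r$ if $i$ and $j$ lie in different clusters and $T_i\wedge T_j>0$;
2. every cluster with more than one element contains a linked pair;
3. a sphere that forms a cluster by itself is not removed.

We have two examples in mind.

**(A) The classical system.** A weak solution without removals is $M$-admissible if the connected components of the graph of links have at most $M$ elements.

**(B) The system with interrupted avalanches.** Let $M\ge2$ and start with singletons. Whenever two present spheres in different clusters become linked, unite their clusters, taking one pair at a time in case of ties. If the union has more than $M/2$ elements, remove it. At time zero, also remove any cluster with two centers closer than $5R$. Every solution of this system is $M$-admissible.

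Solutions of (B) are obtained by restarting the constructions of [DE99, Fei03] at the finitely many removal times. These references treat bounded domains, and the constructions apply equally on the torus. Our proofs use only Definitions 2.1 and 2.2.

### 2.2 Global derivation of the Vlasov-Navier-Stokes equation

A *Leray solution* of (1.3) is a distributional solution with initial data $(f^0,u^0)$ such that $f$ is a bounded, weakly continuous family of probability densities, $u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)$, and for almost every $t$

$$
E(t)+\int_0^t\Big(\|\nabla u\|_2^2+\int|v-u|^2f\Big)\le E(0)+\int_0^t\!\!\int g\cdot v\,f,\qquad E=\frac12\|u\|_2^2+\frac12\int|v|^2f. \tag{2.3}
$$

We denote the bounded Lipschitz distance by $d_{\rm BL}$.

**Theorem 2.3.** *Let $T>0$ and $M\in\mathbb N$. Let $f^0\in\mathcal P\cap L^\infty(\mathbb T^3\times\mathbb R^3)$ satisfy $\int|v|^2f^0<\infty$, and let $z_1,z_2,\dots$ be independent with law $f^0$. Then, almost surely, the following holds for every sequence $u_N^0\to u^0$ in $L^2(\mathbb T^3)$ and every sequence of $M$-admissible weak solutions with data $z_1,\dots,z_N,u_N^0$.*

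1. *For large $N$, at most $CN(\log N)^{-1/5}$ spheres belong to clusters with more than one element. In particular, at most this many are removed. The constant $C$ depends only on $T$, $M$, $g$, $f^0$ and $\|u^0\|_2$.*
2. *Every subsequence has a further subsequence along which*
$$
\|u_N-u\|_{L^2((0,T)\times\mathbb T^3)}+\operatorname*{ess\,sup}_{t\le T}d_{\rm BL}(f_N(t),f(t))\to0, \tag{2.4}
$$
*where $(f,u)$ is a Leray solution of (1.3) with data $(f^0,u^0)$.*

*The same holds if the solutions are only given along a subsequence of $N$.*

**Remark 2.4.**

(i) For system (B) the theorem is unconditional. For the classical system it gives an alternative: almost surely, any sequence of weak solutions either satisfies assertions 1 and 2 or contains linked components of unbounded size. We expect that the second case does not occur, but we do not prove this.

(ii) Admissibility alone would allow every sphere to collide, which would change the limit equation. Assertion 1 excludes this.

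(iii) The exceptional null set does not depend on $u_N^0$ or on the choice of weak solutions. Both may depend on the sample in an arbitrary way.

(iv) Suitable $u_N^0$ exist for every divergence free $u^0\in L^2$. Let $\tilde u_N\to u^0$ be mollifications with $\|\tilde u_N\|_\infty\le N^{1/2}$. With the operator $\mathcal K$ from Section 3, subtract $\mathcal K_{X_i^0,R}(\tilde u_N-V_i^0)$ for each sphere present at time zero.

(v) Other fixed values of the viscosity, of $NR$ and of $Nm$ only change constants.

### 2.3 Propagation of chaos

**Theorem 2.5.** *In the setting of Theorem 2.3, assume that $f^0$ has compact support and that (1.3) has a Leray solution $(f,u)$ with data $(f^0,u^0)$ and $\nabla u\in L^\infty((0,T)\times\mathbb T^3)$. Then (2.4) holds for the whole sequence.*

This follows from Theorem 2.3 and Lemma A.1.

### 2.4 Notation

- All statements are meant for large $N$. In Sections 3–5 we write $u$ for $u_N$.
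- $A\lesssim B$ means $A\le CB$, with $C$ as in Theorem 2.3. In Lemma 3.1, $C$ may also depend on the profile $W$.
- $A\lessapprox B$ means $A\lesssim(\log N)^{c}B$ for a universal $c$.
- We abbreviate $X_{ij}=X_i-X_j$ and use the parameters
$$
r=N^{-0.65},\qquad\delta=N^{-0.502},\qquad d=N^{-0.34},\qquad L=(\log N)^{1/5},\qquad a=5^{M+1}.
$$
- $\Phi$ is the Oseen tensor on $\mathbb R^3$ and $\mathbb P$ is the Leray projection.

## 3 Some preliminary estimates on the microscopic system

Throughout Sections 3 and 4 we fix an $M$-admissible solution with $\|u_N^0\|_2^2+\frac1N\sum_i|V_i^0|^2\lesssim1$. By (2.2),

$$
\operatorname*{ess\,sup}_t\Big(\|u\|_2^2+\frac1N\sum_{T_i>t}|V_i|^2\Big)+\int_0^T\|u\|_{H^1}^2\lesssim1. \tag{3.1}
$$

In particular $|V_i|\lesssim N^{1/2}$. If a test function $\phi$ equals a vector $\phi_i(t)$ near each $B_i(t)$, then (2.1) becomes

$$
\begin{aligned}
&\int_0^T\!\!\int\big(u\cdot\partial_t\phi-\nabla u:\nabla\phi-(u\cdot\nabla u)\cdot\phi\big)+\int u_N^0\cdot\phi(0)\\
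&\qquad+\frac1N\sum_{T_i>0}\Big(\int_0^{T_i}(V_i\cdot\dot\phi_i+g\cdot\phi_i)+V_i^0\cdot\phi_i(0)\Big)=0.
\end{aligned} \tag{3.2}
$$

For a cluster $\mathcal C$, let $t_{\mathcal C}$ be the first time at which it contains a linked pair, with $t_{\mathcal C}=T$ for singletons. For $i\in\mathcal C$ put $\hat T_i=T_i\wedge t_{\mathcal C}$. Then

$$
\mathcal I_{ij}(\hat T_i\wedge T_j)\le1/r\qquad\text{whenever }j\ne i\text{ and }\hat T_i\wedge T_j>0. \tag{3.3}
$$

Fix a smooth radial function $\chi$ that equals $1$ on $B_1$ and is supported in $B_2$. With $\chi_{X,\varrho}=\chi((\cdot-X)/\varrho)$, define

$$
\mathcal K_{X,\varrho}\psi=\chi_{X,\varrho}\psi+\nabla\chi_{X,\varrho}\times\mathcal A_X\psi,\qquad\mathcal A_X\psi(x)=\int_0^1s\,\psi(X+s(x-X))\times(x-X)\,ds .
$$

If $\operatorname{div}\psi=0$, then $\operatorname{curl}\mathcal A_X\psi=\psi$, and so $\mathcal K_{X,\varrho}\psi=\operatorname{curl}(\chi_{X,\varrho}\mathcal A_X\psi)$ is divergence free. This field equals $\psi$ on $B_\varrho(X)$, is supported in $B_{2\varrho}(X)$, and depends only on the values of $\psi$ there.

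### 3.1 The drag law

A *profile* is a compactly supported Lipschitz matrix field $W$ on $\mathbb R^3$ with divergence free columns and $W=\mathrm{Id}$ on $B_1$. Set $W_i=W((\cdot-X_i)/R)$. For $t<\hat T_i$ define

$$
q_i=N\int W_i^Tu,\qquad A_i\cdot e=N\int\nabla u:\nabla(W_ie)\quad(e\in\mathbb R^3),\qquad h_i=N\int W_i^T\big((V_i-u)\cdot\nabla u\big).
$$

Let $q_i^0$ be defined like $q_i$, with $u_N^0$ in place of $u$.

**Lemma 3.1.** *If $\hat T_i>0$, then $P_i:=V_i+q_i$ has an absolutely continuous representative on $[0,\hat T_i]$, and*

$$
\dot P_i=g-A_i+h_i,\qquad P_i(0)=V_i^0+q_i^0. \tag{3.4}
$$

*Moreover $|q_i|+|q_i^0|\lesssim N^{-1/2}$ and, summing over such $i$,*

$$
\sum_i\Big(|q_i^0|+\int_0^{\hat T_i}(|q_i|+|h_i|)\Big)+\frac1N\sum_i\int_0^{\hat T_i}|A_i|^2\lesssim1. \tag{3.5}
$$

**Proof.** By (3.3), the supports of the $W_i$ are disjoint and meet no other sphere. Test (3.2) with $\zeta(t)W_ie$, where $\zeta\in C_c^\infty([0,\hat T_i))$. To make this function constant near $B_i$, first dilate $W$ by a factor larger than one, and then let the factor tend to one. Since $\int u\cdot\partial_tW_ie=\int(V_i\cdot\nabla u)\cdot W_ie$, we obtain (3.4).

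Let $U_i$ be a ball of radius $CR$ around $X_i$ that contains the support of $W_i$. Then

$$
|q_i|\lesssim R^{1/2}\|u\|_{L^2(U_i)},\qquad|A_i|\lesssim N^{1/2}\|\nabla u\|_{L^2(U_i)},\qquad|h_i|\lesssim\|\nabla u\|_{L^2(U_i)}^2 .
$$

The last bound uses the Poincaré inequality and the fact that $V_i$ is the mean of $u$ over $B_i$. The bound for $q_i^0$ is the same as for $q_i$. Summing and using (3.1) gives the claim. ∎

We need a particular family of profiles. Let $\mathcal W=6\pi\,\Phi*\delta_{\partial B_1}$ be the Stokes flow around the unit ball, where $\delta_{\partial B_1}$ is the normalized surface measure. It equals $\mathrm{Id}$ in $B_1$ and satisfies $\|\nabla\mathcal We\|_2^2=6\pi|e|^2$. For $k\ge2$ set $W^k=\mathcal K_{0,k}\mathcal W$. The decay of $\mathcal W$ gives

$$
\|\nabla W^ke\|_2^2\to6\pi|e|^2\qquad\text{as }k\to\infty. \tag{3.6}
$$

Now take $k=a$ and cut off the pressure with $\chi_{0,a}$. This gives

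$$-\Delta W^a+\nabla p=6\pi(\delta_{\partial B_1}\mathrm{Id}-\omega)$$

with a smooth matrix field $\omega$ supported in $\{a\le|x|\le2a\}$. Integrating the equation shows $\int\omega=\mathrm{Id}$. Since $6\pi\,\Phi*\omega=\mathcal W-W^a$, we also have

$$
\Phi*\omega=0\qquad\text{in }B_a. \tag{3.7}
$$

Put $\omega_R=R^{-3}\omega(\cdot/R)$. As $6\pi NR=1$, the profile $W^a$ yields

$$
A_i=V_i-\bar u_i,\qquad\bar u_i:=\int\omega_R(x-X_i)^Tu(x)\,dx. \tag{3.8}
$$

In Sections 4 and 5, the quantities $P_i,q_i,h_i$ refer to this profile.

### 3.2 The fluid equation with a measure as source

If $T_j>0$, extend $X_j$ as a constant after $T_j$. Let $\eta_j:[0,T]\to[0,1]$ be the piecewise affine function that equals $1$ up to time $T_j+R^{3/2}$ and $0$ from time $T_j+2R^{3/2}$ on. If $T_j=0$, let $\eta_j=0$. We call $j$ *visible* while $\eta_j>0$. For visible $j$ set

$$
D_j=B_{aR}(X_j),\qquad b_j=R^{1/2}\|\nabla u\|_{L^2(D_j)}+R^{5/6}\|u\|_{L^6(D_j)},
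$$

and set $b_j=0$ otherwise.

A sphere moves by $O(R)$ in time $2R^{3/2}$. Hence visible spheres in different clusters are at distance at least $r/2$, and each point lies in at most $M$ of the balls $D_j$. Hölder's inequality gives $\sum_j\|u\|_{L^6(D_j)}^2\lesssim N^{2/3}\|u\|_6^2$. Therefore

$$
\sum_j\int_0^Tb_j^2\lesssim N^{-1},\qquad\Big\|\sum_jb_j\Big\|_{L^2(0,T)}\lesssim1. \tag{3.9}
$$

**Lemma 3.2.** *There are forces $F_j(t)$ with $|F_j|\lesssim b_j$ and a nonnegative measure $\beta$ on $[0,T]\times\mathbb T^3$ of mass $\lesssim N^{-2/3}$ such that the following holds. The measure*

$$
\mu=\delta_{t=0}\otimes u_N^0-(u\cdot\nabla u)\,dt\,dx+\sum_jF_j(t)\,\delta_{X_j(t)}\,dt
$$

*has total variation $\|\mu\|\lesssim1$. Every divergence free $\psi\in W^{1,\infty}(0,T;C^2(\mathbb T^3))$ with $\psi(T)=0$ satisfies*

$$
\begin{aligned}
\Big|\int_0^T\!\!\int u\cdot(\partial_t\psi+\Delta\psi)+\int\psi\cdot d\mu\Big|
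&\lesssim\sum_j\int_0^Tb_j\sup_{D_j}\big(R|\nabla\psi|+R^{5/3}|\partial_t\psi|\big)\\
&\quad+\int\sup_{B_{2aR}(y)}|\psi(s,\cdot)|\,d\beta(s,y).
\end{aligned} \tag{3.10}
$$

**Proof.** **Step 1:** *Cutting off near the spheres.* Number the elements of a cluster by $k=1,2,\dots$ and put $\varrho_k=2\cdot5^{M-k}R$. Starting from $\psi^0=\psi$, define

$$
\psi^k=\psi^{k-1}-\mathcal L_k\psi,\qquad\mathcal L_k\psi:=\eta_k\,\mathcal K_{X_k,\varrho_k}\psi^{k-1}.
$$

We claim that $\psi^k=0$ on $B_{\varrho_k}(X_l)$ for all $l\le k$ with $\eta_l=1$. This is clear for $l=k$. Let $l<k$ and argue by induction. If $B_{2\varrho_k}(X_k)$ does not meet $B_{\varrho_k}(X_l)$, then step $k$ changes nothing on the latter ball. Otherwise $B_{2\varrho_k}(X_k)\subset B_{\varrho_{k-1}}(X_l)$. There $\psi^{k-1}=0$, so that $\mathcal L_k\psi=0$. This proves the claim.

The field $\mathcal L_j\psi$ is supported in $D_j$ and depends only on $\psi|_{D_j}$. Different clusters therefore do not interfere. Consequently $\psi^\flat=\psi-\sum_j\mathcal L_j\psi$ is a test function that vanishes near all present spheres.

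Let $\dot{\mathcal L}_j$ be the time derivative of the operator $\mathcal L_j$. Since $|V_l|/R+|\dot\eta_l|\lesssim R^{-3/2}$, the formula for $\mathcal K$ gives

$$
|\mathcal L_j\psi|\lesssim\sup_{D_j}|\psi|,\qquad R|\nabla\mathcal L_j\psi|+R^{3/2}|\dot{\mathcal L}_j\psi|\lesssim\sup_{D_j}(|\psi|+R|\nabla\psi|). \tag{3.11}
$$

**Step 2:** *Identification of the terms.* Insert $\psi^\flat$ into (3.2). The correction $\mathcal L_j\psi$ produces the term

$$
\mathcal F_j(\psi)=\int\big(\nabla u:\nabla\mathcal L_j\psi-u\cdot\dot{\mathcal L}_j\psi\big).
$$

By (3.11) and $\|u\|_{L^1(D_j)}\lesssim R^{5/2}\|u\|_{L^6(D_j)}$, it is bounded by $Cb_j\sup_{D_j}(|\psi|+R|\nabla\psi|)$. Define $F_j\cdot e=\mathcal F_j(e)$ for constant vectors $e$. Then

$$|\mathcal F_j(\psi)-F_j\cdot\psi(X_j)|\lesssim Rb_j\sup_{D_j}|\nabla\psi|.$$

The term $\int u\cdot\mathcal L_j\partial_t\psi$ is bounded by $CR^{5/3}b_j\sup_{D_j}|\partial_t\psi|$.

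The remaining terms contain $u\cdot\nabla u$ and $u_N^0$. They are controlled by the measure $\beta$ obtained by restricting $|u\cdot\nabla u|\,dt\,dx+\delta_{t=0}\otimes|u_N^0|$ to $\bigcup_jD_j$. Its mass is at most

$$
C\int_0^T\sum_jR\|u\|_{L^6(D_j)}\|\nabla u\|_{L^2(D_j)}+C(NR^3)^{1/2}\lesssim N^{-2/3}.
$$

The bound on $\|\mu\|$ follows from (3.1) and (3.9). ∎

## 4 A small family of velocity fields

### 4.1 Active spheres

We follow a sphere only as long as it is neither fast nor crowded. If $\hat T_i=0$, put $\tau_i'=0$. Otherwise let $\tau_i'$ be the minimum of $\hat T_i$ and the first time at which $|P_i|\ge L/2$. By Lemma 3.1, $\sum_i\sup_t|P_i|\lesssim N$. Hence

$$
\#\{i:\tau_i'<\hat T_i\}\lesssim N/L. \tag{4.1}
$$

Next, go forward in time. Suppose that at time $t$ there are $20$ indices, not selected before and with $\tau_i'>t$, whose centers form a set of diameter at most $d$. Select them, put $\tau_i=t$ for them, and repeat. For all indices that are never selected put $\tau_i=\tau_i'$. We call $i$ *active* for $t<\tau_i$.

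Active spheres satisfy $|V_i|\le L$. At any time, a set of diameter $d$ contains at most $19$ active centers. Thus, for all $y$ and $\varrho$,

$$
\#\{i\text{ active}:|X_i-y|\le\varrho\}\lesssim(1+\varrho/d)^3. \tag{4.2}
$$

**Lemma 4.1.** *If $i$ is active and $j\ne i$ is visible, then $|X_{ij}|\ge r/2$. Let $J_{ij}$ be the set of times at which, in addition, $|X_{ij}|\le2d$. Then*

$$
\sum_{i\ne j}\int_{J_{ij}}\frac{b_j}{|X_{ij}|}\,dt\lessapprox N^{0.495}.
$$

**Proof.** The first claim follows from (3.3), and so does $\int_{J_{ij}}|X_{ij}|^{-2}\lesssim1/r$. The times after $T_j$ contribute at most $CR^{3/2}r^{-2}\le1$ to this integral.

Fix $j$. Divide $[0,T]$ into at most $C(L+\int_0^{T_j}|V_j|)/d$ intervals of length at most $d/L$, on each of which $X_j$ moves by at most $d$. If $J_{ij}$ meets such an interval, then at its beginning $i$ is active and within distance $4d$ of $X_j$. By (4.2), this holds for boundedly many $i$. By (3.1), at most $CNL/d$ of the sets $J_{ij}$ are therefore nonempty.

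Now apply the Cauchy-Schwarz inequality. By (4.2) and (3.9), $\sum_{i\ne j}\int_{J_{ij}}b_j^2\lesssim N^{-1}$. The sum in question is thus at most

$$
CN^{-1/2}\Big(\frac{NL}{dr}\Big)^{1/2}=CL^{1/2}N^{0.495}.\qquad∎
$$

### 4.2 The dual problem

Let $\Gamma(\sigma,\cdot)$ be the kernel of $e^{\sigma\Delta}\mathbb P$ on $\mathbb T^3$. On $\mathbb R^3$ this kernel satisfies the classical bounds $|\nabla^k\Gamma|\lesssim(|x|+\sqrt\sigma)^{-3-k}$. On a fundamental cell, the periodic kernel differs from it by a function that is bounded with all spatial derivatives, uniformly for $\sigma\le T$. We set

$$
\Gamma_R=\Gamma*\omega_R,\qquad\tilde\Gamma(\sigma,x)=\Gamma_R(\sigma,x)\,\zeta\big((|x|^2+\sigma)/d^2\big),
$$

where $\zeta$ is smooth, vanishes on $[0,1/4]$ and equals $1$ on $[1,\infty)$. For $k\le2$ and $\sigma\le T$,

$$
|\nabla^k\Gamma_R|\lesssim(|x|+\sqrt\sigma+R)^{-3-k},\qquad|\nabla^k\tilde\Gamma|\lesssim(|x|+\sqrt\sigma+d)^{-3-k}. \tag{4.3}
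$$

For $t\le\tau_i$ define the matrix field

$$
\psi_{i,t}(s,y)=\mathbf 1_{s<t}\int_s^t\Gamma_R(s'-s,y-X_i(s'))\,ds'.
$$

Define $\tilde\psi_{i,t}$ in the same way with $\tilde\Gamma$. The columns of $\psi_{i,t}$ are divergence free, and

$$
-(\partial_s+\Delta)\psi_{i,t}=\mathbf 1_{s<t}\,\mathbb P\omega_R(\cdot-X_i(s)). \tag{4.4}
$$

**Lemma 4.2.** *Let $s<t\le\tau_i$ and $\varrho=|y-X_i(s)|$. Then:*

1. *$|\nabla^k\psi_{i,t}|\lessapprox(\varrho+R)^{-1-k}$ for $k=0,1$, and*
$$|\partial_s\psi_{i,t}|\lessapprox(\varrho+R)^{-2}+(\varrho+R+\sqrt{t-s})^{-3}.$$
*The same bounds hold for $\tilde\psi_{i,t}$ with $d$ in place of $R$.*
2. *$\psi_{i,t}=\tilde\psi_{i,t}$ if $\varrho>2d$.*
3. *If $y\in D_i(s)$, then $|\psi_{i,t}|+R|\nabla\psi_{i,t}|\lessapprox(t-s)^{-1/2}$.*

**Proof.** Write $\sigma=s'-s$. Since $|V_i|\le L$, we have

$$\varrho+\sqrt\sigma\lesssim L\big(|y-X_i(s+\sigma)|+\sqrt\sigma\big).$$

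Assertion 1 follows by integrating (4.3), using

$$
\partial_s\psi_{i,t}=-\Gamma_R(t-s,y-X_i(t))-\int_s^t(V_i(s')\cdot\nabla)\Gamma_R(s'-s,y-X_i(s'))\,ds'.
$$

For assertion 2, note that the two kernels differ only if $\sigma\le d^2$ and $|y-X_i(s+\sigma)|\le d$. In that case $\varrho\le d+Ld^2\le2d$.

For assertion 3, replace $X_i(s')$ by $X_i(s)$ in the definition of $\psi_{i,t}$. This changes $\nabla^k\psi_{i,t}$ by at most

$$C\int_0^TL\sigma(\sqrt\sigma+R)^{-4-k}\,d\sigma\lessapprox R^{-k}.$$

Passing to the kernel on $\mathbb R^3$ costs $O(1)$. For that kernel, $\int_0^\infty\Gamma_R\,d\sigma=\Phi*\omega_R$, which vanishes in $B_{aR}$ by (3.7). So we may replace $\int_0^{t-s}$ by $-\int_{t-s}^\infty$. The $k$-th derivative of this integral is bounded by $C(\sqrt{t-s}+R)^{-1-k}$. ∎

### 4.3 Sampling the source

For a vector measure $\nu$ on $[0,T]\times\mathbb T^3$ put

$$
w_\nu(t,x)=\int_{\{s<t\}}\tilde\Gamma(t-s,y-x)^T\,\nu(ds,dy).
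$$

Then

$$
\int_0^tw_\nu(s,X_i(s))\,ds=\int\tilde\psi_{i,t}^T\,d\nu. \tag{4.5}
$$

Let $C_0$ be an integer that bounds $\|\mu\|$ in Lemma 3.2. Consider all sums $\nu$ of at most $3N^{0.98}$ atoms such that $\|\nu\|\le4C_0$ and all positions and weights have coordinates in $N^{-10}\mathbb Z$. Let $\mathcal N_N$ be the set of the corresponding fields $w_\nu$. It depends only on $N,T,M,C_0$, and

$$
\log\#\mathcal N_N\lessapprox N^{0.98}. \tag{4.6}
$$

**Proposition 4.3.** *There is $w=w_\nu\in\mathcal N_N$ such that the errors*

$$\epsilon_i(t):=\int_0^t\big(\bar u_i(s)-w(s,X_i(s))\big)\,ds$$

*satisfy*

$$
\sum_i\int_0^{\tau_i}|\epsilon_i(t)|\,dt\lessapprox N^{0.495}. \tag{4.7}
$$

*Moreover, $|\int\phi\cdot d(\nu-\mu)|\lesssim N^{-1/5}\|\phi\|_{W^{1,\infty}}$ for all Lipschitz $\phi$.*

**Proof.** For $t$-dependent vectors $\xi_i(t)$ write $[\xi]=\sum_i\int_0^{\tau_i}|\xi_i(t)|\,dt$.

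**Step 1:** *Proof that $\big[\int_0^t\bar u_i-\int\psi_{i,t}^Td\mu\big]\lessapprox N^{0.36}$.* By (4.4), we may apply (3.10) to the columns of $\psi_{i,t}$. We integrate the right-hand side in $t$ and use Lemma 4.2. In these estimates, a sum over $i$ at time $s$ runs over the active spheres.

The terms with $j=i$ contribute

$$\lessapprox\sum_i\int b_i\,(1+R^{5/3}R^{-2})\lesssim N^{1/3}.$$

For $j\neq i$, (4.2) and Lemma 4.1 give $\sum_i|X_{ij}|^{-2}\lesssim r^{-2}+d^{-3}$. These terms therefore contribute

$$\lessapprox\sum_j\int b_j\,R\sum_{i\ne j}|X_{ij}|^{-2}\lesssim N^{0.3}.$$

Finally, $\sum_i(|X_i-y|+R)^{-1}\lesssim R^{-1}+d^{-3}\lesssim N^{1.02}$ for all $y$. So the term with $\beta$ contributes $\lessapprox N^{1.02-2/3}$.

**Step 2:** *Proof that $\big[\int(\psi_{i,t}-\tilde\psi_{i,t})^Td\mu\big]\lessapprox N^{0.495}$.* The integrand is $\lessapprox(|y-X_i(s)|+R)^{-1}$, and it vanishes outside $U_i=B_{2d}(X_i(s))$. By (4.2), these balls have bounded overlap. We treat the parts of $\mu$ separately.

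- The initial datum contributes $\lessapprox\sum_id^{1/2}\|u_N^0\|_{L^2(U_i)}\lesssim(Nd)^{1/2}=N^{0.33}$.
- By Hölder's inequality, the convective term contributes $\lessapprox\int\sum_i\|u\|_{L^6(U_i)}\|\nabla u\|_{L^2(U_i)}\lesssim N^{1/3}$.
- By assertions 1 and 3 of Lemma 4.2, the force $F_i$ itself contributes $\lessapprox\sum_i\int b_i/d\lesssim N^{0.34}$.
- By Lemma 4.1, the forces $F_j$ with $j\neq i$ contribute $\lessapprox N^{0.495}$.

**Step 3:** *A variance bound.* Let $H=\bigoplus_iL^2(0,\tau_i;\mathbb R^3)$. For $p=(s,y)$ define $\Psi(p):\mathbb R^3\to H$ by

$$\Psi(p)e=\big(t\mapsto\tilde\psi_{i,t}(p)^Te\big)_i .$$

Let $\pi p=(s',y')$ be obtained by rounding $p$ to a grid of mesh $h\sim N^{-1/5}$, with $s'\le s$. We claim that

$$
\|\Psi(p)-\Psi(\pi p)\|^2\lessapprox N^{0.97}. \tag{4.8}
$$

Only spheres that are active at time $s'$ contribute. Put $\ell=N^{-1/20}$.

If $|X_i(s')-y'|\ge\ell$, then $\tilde\psi_{i,t}$ has Lipschitz constant $\lessapprox\ell^{-3}$ on the segment from $\pi p$ to $p$. All such $i$ together contribute $\lessapprox Nh^2\ell^{-6}\sim N^{0.9}$.

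For the other $i$ we bound the two values separately. If such an $i$ is still active at time $s$, then $|X_i(s)-y|\le2\ell$. By (4.2),

$$
\sum_{|X_i-y|\le2\ell}(|X_i-y|+d)^{-2}\lesssim\ell d^{-3}=N^{0.97}.
$$

The same bound holds at $\pi p$. This proves (4.8).

**Step 4:** *Choice of $\nu$.* We may assume $\mu\neq0$. Write $\mu=e|\mu|$ with $|e|=1$. Let $p_1,\dots,p_n$, with $n=\lceil N^{0.98}\rceil$, be auxiliary independent points with law $|\mu|/\|\mu\|$. Set

$$
\nu'=\pi_\#\mu+\frac{\|\mu\|}n\sum_{k=1}^ne(p_k)\,(\delta_{p_k}-\delta_{\pi p_k}).
$$

The random element $\int\Psi\,d\nu'$ of $H$ has mean $\int\Psi\,d\mu$. By (4.8), its variance is $\lessapprox N^{0.97}/n\le N^{-0.01}$. Hence there is a realization with

$$
\Big[\int\tilde\psi_{i,t}^T\,d(\nu'-\mu)\Big]\le(NT)^{1/2}\Big\|\int\Psi\,d(\nu'-\mu)\Big\|_H\lessapprox N^{0.495}.
$$

The measure $\nu'$ has at most $2n+Ch^{-4}$ atoms, and $\|\nu'\|\le3C_0$. It differs from $\mu$ by dipoles of length $O(h)$. Let $\nu$ be obtained by rounding its positions and weights to precision $N^{-10}$. By Lemma 4.2, this changes the last estimate by $o(1)$. Together with Steps 1 and 2 and (4.5), this proves the proposition. ∎

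## 5 Most spheres have no close encounter

### 5.1 Independent particles in a prescribed field

Let $w\in\mathcal N_N$. This field is bounded, measurable in time and smooth in space. Put

$$G(t,x)=\sup_{|x'-x|\le d}\big(|w|+|\nabla w|\big)(t,x').$$

By (4.3), $G$ is bounded by the convolution of $|\nu|$ with $C(|x|+\sqrt\sigma)^{-4}$. Hence

$$
\|G\|_{L^{6/5}((0,T)\times\mathbb T^3)}\lesssim1. \tag{5.1}
$$

Let $Y_i$ solve

$$\ddot Y_i=g+w(t,Y_i)-\dot Y_i,\qquad(Y_i,\dot Y_i)(0)=z_i .$$

These paths are independent. The law $f^w(t)$ of $(Y_i,\dot Y_i)(t)$ solves the Vlasov equation with field $w$, and

$$
f^w\le e^{3T}\|f^0\|_\infty. \tag{5.2}
$$

Let $\vartheta_i$ be the first time at which $|\dot Y_i|\ge L$, or $T$ if there is none. We call $i$ *regular* if $|V_i^0|<L$ and $\int_0^{\vartheta_i}G(t,Y_i)^{6/5}dt\le L^4$. For regular $i$, Hölder's inequality gives

$$
|\dot Y_i(t)-\dot Y_i(t')|\lesssim L^4|t-t'|^{1/6}\qquad\text{on }[0,\vartheta_i]. \tag{5.3}
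$$

Write $Y_{ij}=Y_i-Y_j$. We single out two kinds of tuples of regular indices.

- A pair $\{i,j\}$ is *close* if, on $[0,\vartheta_i\wedge\vartheta_j]$, either $\min|Y_{ij}|\le4\delta$ or $\int|Y_{ij}|^{-2}\ge N^{0.645}$.
- A set of $20$ indices is *crowded* if the $Y_i$ have diameter at most $2d$ at some time $t\le\min_i\vartheta_i$.

Finally, fix a sequence $(\varphi_k)$ that is dense in the unit ball of $C_c([0,T]\times\mathbb T^3\times\mathbb R^3)$.

**Lemma 5.1.** *With probability at least $1-\exp(-N^{0.99})$, the following holds simultaneously for all $w\in\mathcal N_N$.*

1. *At most $CN/L$ indices are not regular.*
2. *Every family of disjoint close pairs, and every family of disjoint crowded sets, has at most $N/L$ members.*
3. *For $k\le N$,*
$$\Big|\frac1N\sum_i\int_0^T\varphi_k(t,Y_i,\dot Y_i)\,dt-\int_0^T\!\!\int\varphi_kf^w\Big|\le\frac1L .$$

**Proof.** By (4.6), it suffices to show that for fixed $w$ each assertion fails with probability at most $CN\exp(-cN/L^2)$.

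**Step 1:** *Assertions 1 and 3.* By (5.2), on the event $\{|\dot Y_i(t)|\le L\}$ the position $Y_i(t)$ has density at most $CL^3$. By (5.1) and Markov's inequality, $i$ fails to be regular with probability at most $C/L$. Both assertions now follow from Hoeffding's inequality.

**Step 2:** *A pair is close with probability $\lessapprox N^{-1.004}$.* Suppose that $|Y_{ij}|\le4\delta$ at some time. Then $|Y_{ij}|\le6\delta$ at the preceding point of a time grid of mesh $\delta/L$. This has probability at most

$$C(L/\delta)L^3\delta^3\lessapprox N^{-1.004}.$$

Now assume that $|Y_{ij}|>4\delta$ throughout, and let $v_*=N^{-0.02}$. We split $\int|Y_{ij}|^{-2}$ into three parts.

*Times with $|Y_{ij}|>N^{-0.32}$.* These contribute at most $TN^{0.64}$.

*Times with $|Y_{ij}|\le N^{-0.32}$ and $|\dot Y_{ij}|\le v_*$.* By (5.2), their contribution has expectation at most $CN^{-0.32}v_*^3$. It therefore exceeds $N^{0.64}$ with probability at most $CN^{-1.02}$.

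*The remaining times.* By (5.3), we can divide the time interval into $\lessapprox v_*^{-6}$ pieces of length at most $v_*^6$, on each of which $\dot Y_{ij}$ varies by at most $v_*/2$. Consider a piece that contains one of the remaining times. On it, $Y_{ij}$ stays in $B_{1/4}$, and $\dot Y_{ij}\cdot e\ge v_*/2$ for some unit vector $e$. So this piece contributes at most

$$\int\max(|Y_{ij}\cdot e|,4\delta)^{-2}\,dt\lesssim\frac1{v_*\delta}.$$

The total is $\lessapprox v_*^{-7}\delta^{-1}=N^{0.642}$.

Outside the exceptional events, the sum of the three parts is less than $N^{0.645}$.

**Step 3:** *Assertion 2.* A time grid of mesh $d/L$ shows that a given set of $20$ indices is crowded with probability at most $C(L/d)(L^3d^3)^{19}$. Thus the expected number of crowded sets is $\lessapprox N^{0.96}$. By Step 2, the expected number of close pairs is $\lessapprox N^{0.996}$.

Let $\Lambda$ be either of these expectations. Events that concern disjoint sets of indices are independent. Hence $k$ disjoint tuples occur with probability at most $\Lambda^k/k!$. For $k=\lceil N/L\rceil$ this is at most $e^{-k}$. ∎

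**Remark 5.2.** Consider independent particles with a bounded, compactly supported initial density that move in a fixed bounded Lipschitz field. Their velocities are Lipschitz in time, so $v_*^{-7}$ improves to $v_*^{-2}$ in Step 2. Taking $N^{-0.6}$ in place of $\delta$, we find that a particle is linked to a given path with probability $O(N^{-1.02})$. Summing over trees, a linked component with more than $k$ elements has probability $O(N^{1-k/50})$. This motivates Definition 2.2 and is not used below.

### 5.2 Proof of assertion 1 of Theorem 2.3

We apply the Borel-Cantelli lemma for each integer $C_0$, together with the law of large numbers. Almost surely, the conclusions of Lemma 5.1 hold for all large $N$, and

$$\frac1N\sum_i|V_i^0|^2\to\int|v|^2f^0 .$$

Fix such a sample and an admissible solution, and let $w$ be given by Proposition 4.3. We call $i$ *tracked* if it is regular, $\vartheta_i\ge\tau_i$, and

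$$
\sup_{[0,\tau_i]}|X_i-Y_i|\le\delta,\qquad\int_0^{\tau_i}|V_i-\dot Y_i|\le(T+1)\delta. \tag{5.4}
$$

**Step 1:** *All but $CN/L$ spheres are tracked.* A regular index with $\tau_i=0$ is trivially tracked. For $\tau_i>0$ put

$$
\mathcal E_i=|q_i^0|+\int_0^{\tau_i}(|\epsilon_i|+|q_i|+|h_i|).
$$

By (3.5) and (4.7), $\sum_i\mathcal E_i\lessapprox N^{0.495}$. So all but $N^{0.999}$ of these indices satisfy $\mathcal E_i\le N^{-0.503}$. We show that every regular index with this property is tracked.

By (3.4) and (3.8), the function $\tilde P_i=P_i-\epsilon_i$ satisfies

$$
\dot X_i=\tilde P_i+\epsilon_i-q_i,\qquad\dot{\tilde P}_i=g+w(t,X_i)-\tilde P_i-\epsilon_i+q_i+h_i.
$$

As long as $t\le\tau_i\wedge\vartheta_i$ and $|X_i-Y_i|\le d$, Gronwall's inequality yields

$$
|X_i-Y_i|+|\tilde P_i-\dot Y_i|\le2\mathcal E_i\exp\Big(2T+\int_0^{\vartheta_i}G(t,Y_i)\,dt\Big)\le2N^{-0.503}e^{3T+L^4}\le\delta.
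$$

Here we used $e^{L^4}=N^{o(1)}$. By continuity, this bound holds on all of $[0,\tau_i\wedge\vartheta_i]$.

Suppose that $\vartheta_i<\tau_i$, so that $|\dot Y_i(\vartheta_i)|=L$. Recall that $|V_i|\le L/2+1$ while $i$ is active. If $\vartheta_i\ge\sqrt\delta$, then the mean of $\dot Y_i$ over $[\vartheta_i-\sqrt\delta,\vartheta_i]$ has modulus at most $L/2+2$. If $\vartheta_i<\sqrt\delta$, we use $|\dot Y_i(0)|\le L/2+1$ instead. Both cases contradict (5.3). Hence $\vartheta_i\ge\tau_i$, and (5.4) follows.

**Step 2:** *Counting the clusters.* The sets of $20$ indices selected in Section 4.1 are disjoint. Each of them either contains an untracked index or, by (5.4), is crowded. So there are at most $CN/L$ of them. Together with (4.1), this shows that the set

$$
\mathcal B=\{i:\ i\text{ is not tracked, or }\tau_i<\hat T_i\}
$$

has at most $CN/L$ elements.

Let $\mathcal C$ be a cluster with more than one element that does not meet $\mathcal B$. Choose $i,j\in\mathcal C$ with $\mathcal I_{ij}(t_{\mathcal C})\ge1/r$. Then $\tau_i=\tau_j=t_{\mathcal C}$. If $\{i,j\}$ were not close, (5.4) would give $|X_{ij}|\ge|Y_{ij}|/2$ on $[0,t_{\mathcal C}]$. It would follow that

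$$
\mathcal I_{ij}(t_{\mathcal C})\le\frac1{2\delta}+4N^{0.645}<\frac1r ,
$$

a contradiction. Thus $\{i,j\}$ is close. Different clusters give disjoint pairs, so Lemma 5.1 leaves at most $N/L$ such clusters. Since every cluster has at most $M$ elements, assertion 1 follows. ∎

## 6 Passage to the limit

We now prove assertion 2 of Theorem 2.3. We restore the index $N$ on $u_N,\mu_N,\nu_N,w_N$ and pass to subsequences freely.

Let $\mathcal G$ be the set of tracked spheres that form a cluster by themselves and satisfy $\tau_i=T$. By Section 5.2, its complement has $o(N)$ elements. By (3.9), this implies

$$
\sum_{j\notin\mathcal G}\int_0^T|F_j|\to0. \tag{6.1}
$$

**Step 1:** *Convergence of the fluid velocity.* By (3.1), $u_N\rightharpoonup u$ in $L^2(0,T;H^1)$. Let $\psi$ be a smooth, time independent, divergence free field, and let $\psi^\flat$ be as in the proof of Lemma 3.2. By (3.2) and (3.11), the function $t\mapsto\int u_N\cdot\psi^\flat$ is bounded in $W^{1,1}(0,T)$. Moreover, $\|\psi-\psi^\flat\|_2^2\lesssim NR^3\|\psi\|_\infty^2\to0$.

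Every Fourier coefficient of $u_N$ is therefore compact in $L^2(0,T)$. Together with the $H^1$ bound, this gives $u_N\to u$ in $L^2((0,T)\times\mathbb T^3)$.

**Step 2:** *Proof that $w_N\to u$ in $L^1$.* Let $\mu_N\rightharpoonup\mu_\infty$. For fixed smooth $\psi$, the right-hand side of (3.10) tends to zero. Hence

$$
\int_0^T\!\!\int u\cdot(\partial_t\psi+\Delta\psi)+\int\psi\cdot d\mu_\infty=0. \tag{6.2}
$$

Choosing for $\psi$ solutions of the backward Stokes equation with smooth sources, we obtain

$$u(t,x)=\int_{\{s<t\}}\Gamma(t-s,y-x)^T\,\mu_\infty(ds,dy).$$

By Proposition 4.3, $\nu_N\rightharpoonup\mu_\infty$. By (4.3) and dominated convergence, $\tilde\Gamma\to\Gamma$ in $L^1((0,T)\times\mathbb T^3)$. Convolution with a fixed $L^1$ kernel turns weak convergence of measures on a compact set into convergence in $L^1$. This proves the claim.

**Step 3:** *The Vlasov equation.* By (5.2), $f^{w_N}$ converges weakly-$*$ in $L^\infty$ to some $f$. By Step 2, $f$ solves the first equation in (1.3) with datum $f^0$. Assertion 3 of Lemma 5.1 and (5.4) show that $f_N$ has the same limit as a measure on $[0,T]\times\mathbb T^3\times\mathbb R^3$.

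The measures $\frac1N\sum_{i\in\mathcal G}\delta_{(X_i,P_i)}$ differ from $f_N$ by $o(1)$ in $d_{\rm BL}$, uniformly for almost every $t$. Their second moments are bounded. By Lemma 3.1, they have the modulus of continuity $C|t-s|^{1/2}+C/N$. The Arzelà-Ascoli argument now gives (2.4), and it shows that $f$ is a weakly continuous family of probability densities.

Since $f$ is bounded and has bounded kinetic energy, $\int f\,dv\in L^\infty(0,T;L^{5/3})$. In particular, $\int_0^T\!\int|v-u|^2f<\infty$.

**Step 4:** *The drag force.* Let $W$ be any profile, and let $A_i,P_i$ be as in Lemma 3.1. For $\varphi\in C_c^\infty((0,T)\times\mathbb T^3\times\mathbb R^3)$, differentiate $\frac1N\sum_{\mathcal G}\varphi(t,X_i,P_i)$ using (3.4). Passing to the limit and comparing with the Vlasov equation yields

$$
\frac1N\sum_{i\in\mathcal G}\int_0^TA_i\cdot\nabla_v\varphi(t,X_i,V_i)\,dt\to\int_0^T\!\!\int(v-u)\cdot\nabla_v\varphi\,f. \tag{6.3}
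$$

Take $\varphi=\psi(t,x)\cdot v\,\chi(v/k)$ and let $k\to\infty$. This is justified because

$$\frac1N\sum_{\mathcal G}\int|A_i|\mathbf 1_{|V_i|>k}\lesssim\frac1k$$

by (3.1) and (3.5). We obtain

$$
\frac1N\sum_{i\in\mathcal G}A_i\,\delta_{X_i}\,dt\rightharpoonup\int(v-u)f\,dv .
$$

There is no concentration at the endpoints of $[0,T]$, again by (3.5).

For $j\in\mathcal G$ we have $\mathcal L_je=W_je$, where $W$ is the fixed profile $\mathcal K_{0,\varrho_1/R}\mathrm{Id}$. For this profile, (3.11) gives

$$|F_j-A_j/N|\lesssim R\|u_N\|_{L^6(D_j)} .$$

Summed over $j$ and integrated in time, this is $O(N^{-1/6})$. Using also (6.1) and Step 1, we conclude that

$$
\mu_\infty=\delta_{t=0}\otimes u^0-\operatorname{div}(u\otimes u)+\int(v-u)f\,dv .
$$

Thus (6.2) is the second equation in (1.3).

**Step 5:** *The energy inequality.* Take the profile $W^k$ and put $U_N=\bigcup_{i\in\mathcal G}B_{2kR}(X_i)$. By (3.6) and the Cauchy-Schwarz inequality,

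$$
\frac1N\sum_{i\in\mathcal G}|A_i|^2\le(1+c_k)\|\nabla u_N\|_{L^2(U_N)}^2,\qquad c_k\to0 .
$$

Since $|U_N|\to0$, we have $\mathbf 1_{U_N^c}\nabla u_N\rightharpoonup\nabla u$ in $L^2$. Let $\varphi$ be supported in $(0,t)$ in time. We combine (6.3) with $|A_i|^2\ge2A_i\cdot\nabla_v\varphi-|\nabla_v\varphi|^2$ and let $k\to\infty$. This gives

$$
\liminf_N\int_0^t\|\nabla u_N\|_2^2\ge\int_0^t\|\nabla u\|_2^2+\int_0^t\!\!\int\big(2(v-u)\cdot\nabla_v\varphi-|\nabla_v\varphi|^2\big)f .
$$

We have $v-u=\nabla_v(|v|^2/2-u\cdot v)$. By truncation and mollification, we can therefore let $\nabla_v\varphi\to v-u$ in $L^2(f\,dx\,dv\,dt)$.

In (2.2), the kinetic energy is lower semicontinuous for almost every $t$, the work of gravity converges, and the initial energy is at most $E(0)+o(1)$. This proves (2.3) and completes the proof of Theorem 2.3. ∎

## A Weak-strong uniqueness

The following argument is a variant of the Lagrangian stability estimate in [HMMM20]. We include it because our Leray solutions carry no moments beyond the energy.

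**Lemma A.1.** *Let $f^0$ be bounded and compactly supported. Let $(f,u)$ and $(\bar f,\bar u)$ be Leray solutions with the same data, and assume $\nabla\bar u\in L^\infty((0,T)\times\mathbb T^3)$. Then the two solutions coincide.*

**Proof.** The superposition principle [AGS08, Theorem 8.2.1] states that a weakly continuous probability solution of a continuity equation with square integrable velocity is the law of a random integral curve. Let $Z=(X,V)$ be such a curve for $f$. Let $\bar Z=(\bar X,\bar V)$ be the characteristic of $\bar u$ with the same starting point. It has law $\bar f$, and $|\bar V|\le K$ for some $K\ge1$. Put

$$
z=u-\bar u,\qquad\alpha=V-u(X),\qquad\bar\alpha=\bar V-\bar u(\bar X),\qquad Q=\mathbb E|Z-\bar Z|^2 .
$$

Then $\bar\alpha$ is bounded and $\alpha-\bar\alpha=-z(X)+O(|Z-\bar Z|)$. Consequently

$$
\dot Q\le CQ+\tfrac14\mathbb E|z(X)|^2. \tag{A.1}
$$

Subtracting the identity $\frac{d}{dt}\frac12\mathbb E|V|^2=\mathbb E[(g-\alpha)\cdot V]$ from (2.3) gives the energy inequality for $u$ with force $\int(v-u)f\,dv$. The usual weak-strong computation for the Navier-Stokes equations then yields

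$$
\frac12\|z(t)\|_2^2+\int_0^t\|\nabla z\|_2^2\le C\int_0^t\|z\|_2^2+\int_0^t\mathbb E\big[(\alpha-\bar\alpha)\cdot z(X)+\bar\alpha\cdot(z(X)-z(\bar X))\big].
$$

The first term in the expectation contributes at most $-\frac34\mathbb E|z(X)|^2+CQ$. For the second term we distinguish two events.

On $\{|V|\le2K\}$, both $X$ and $\bar X$ have bounded densities. We use

$$|z(x)-z(y)|\le C|x-y|\big(\mathcal M|\nabla z|(x)+\mathcal M|\nabla z|(y)\big),$$

where $\mathcal M$ is the maximal function. This event contributes at most $CQ^{1/2}\|\nabla z\|_2$.

On $\{|V|>2K\}$ we have $|Z-\bar Z|\ge1$. This event contributes at most

$$CQ^{1/2}\big((\mathbb E|z(X)|^2)^{1/2}+\|z\|_2\big).$$

Adding (A.1) and applying Young's inequality gives

$$\|z(t)\|_2^2+Q(t)\le C\int_0^t(\|z\|_2^2+Q).$$

Gronwall's inequality concludes the proof. ∎
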